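\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Tr}{Tr}

\title{Balancing Every Prefix via Iterated Regularization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a maximal form of the Koml\'os theorem that holds in every norm. If $X$ is any isotropic log-concave random vector and $\sum_j v_jv_j^\top\preccurlyeq I$, then there are signs for which \emph{every} partial sum $\sum_{j\le t}\eps_jv_j$ has norm $O(\E\|X\|)$. The constant is universal and the order is prescribed. Thus the strong Koml\'os conjecture, which is false in general, holds for matrices of bounded operator norm, even when the cube is replaced by any symmetric isotropic convex body. We also obtain a dimension-free maximal inequality for matrix discrepancy and the corresponding rearrangement theorems. The proof regularizes a barrier, then regularizes the resulting error, and iterates.
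\end{abstract}

\section{Introduction}

In a vector balancing problem, we are given $v_1,\ldots,v_n\in\R^d$ and a norm, and we look for signs that make $\sum_j\eps_jv_j$ short. Random signs often lose a logarithmic factor, and much of the field has been about removing it. Spencer did so for set systems~\cite{S85}, Marcus, Spielman and Srivastava for rank-one matrices~\cite{MSS15}, and Guo, Fang and Lu for the Koml\'os problem~\cite{GFL26}. The last of these proofs gives a general principle: a symmetric convex body contains a signed sum as soon as it supports a density that changes little under the translations by the $v_j$.

Random signs retain one advantage. By L\'evy's maximal inequality, a bound on their total sum automatically extends to the \emph{prefix discrepancy}
\[
\max_{t\le n}\Big\|\sum_{j\le t}\eps_jv_j\Big\|.
\]
This quantity governs rounding over time, and it bounds the constant in Steinitz's rearrangement problem. L\'evy's argument reflects the signs after a stopping time, and a carefully chosen signing does not survive such a reflection. Indeed, the proof in~\cite{GFL26} controls only the total sum. The \emph{strong Koml\'os conjecture}~\cite{BJMSS22} asked for constant $\ell_\infty$ prefix discrepancy for all sequences in the Euclidean unit ball, and Kintali disproved it~\cite{K26}.

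It is therefore natural to ask whether the new balancing principle has a maximal version at all. We show that it does, for every norm, when the covariance of the random signed sum is bounded.

\subsection{Our contribution}

Write $|\cdot|$ for the Euclidean norm, and set
\begin{equation}\label{eq:params}
\delta:=\max_{j\le n}|v_j|,\qquad R:=\Big\|\sum_{j\le n}v_jv_j^\top\Big\|_{\op}^{1/2}.
\end{equation}
Thus $R$ is the operator norm of the matrix with columns $v_j$, and $\delta\le R$.

\begin{theorem}[Maximal Koml\'os theorem]\label{thm:main}
Let $X$ be an isotropic log-concave random vector in $\R^d$, and let $\|\cdot\|$ be any norm on $\R^d$. For every sequence $v_1,\ldots,v_n\in\R^d$ there is $\eps\in\{\pm1\}^n$ such that
\[
\max_{t\le n}\Big\|\sum_{j\le t}\eps_jv_j\Big\|\lesssim\sqrt{\delta R}\;\E\|X\|.
\]
\end{theorem}

For comparison, L\'evy's inequality gives $O(R\,\E\|G\|)$ with $G$ a standard Gaussian. Theorem~\ref{thm:main} lets us replace $G$ by whichever isotropic log-concave vector suits the norm best. For $\ell_\infty$, taking $X$ uniform on a cube removes the factor $\sqrt{\log d}$. In particular, the columns of any orthogonal matrix, in any order, have bounded prefix discrepancy. By Kintali's example, $\sqrt{\delta R}$ cannot be replaced by $\delta$.

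The same argument applies to the operator norm of a matrix series.

\begin{theorem}[Maximal inequality for matrices]\label{thm:matrix}
Let $A_1,\ldots,A_n$ be Hermitian matrices of the same size. Put $\sigma^2:=\|\sum_jA_j^2\|_{\op}$ and $\Gamma:=(\Tr A_iA_j)_{i,j\le n}$. There is $\eps\in\{\pm1\}^n$ such that
\[
\max_{t\le n}\Big\|\sum_{j\le t}\eps_jA_j\Big\|_{\op}\lesssim\sigma+\|\Gamma\|_{\op}^{1/2}.
\]
\end{theorem}

The constant does not depend on the number, the size or the rank of the matrices. Special cases include prefix versions of the Kadison--Singer theorem and of the $O(\sqrt\Delta)$ bound for signing a graph of maximum degree $\Delta$.

Both theorems follow from Theorem~\ref{thm:general}, which covers more than prefixes. A single signing can handle all root-to-vertex paths of a tree at the same cost, or the prefixes of $k$ different orders at the cost of a factor $O(\sqrt k)$.

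\subsection{Related work}

For total sums, the closest results are those of Guo, Fang and Lu~\cite{GFL26}, the elementary version of their argument by Karingula and Lovett~\cite{KL26}, and the bound $O(\delta\,\E\|X\|)$ of~\cite[Theorem~5.4]{RH26}. Akbas and Sra~\cite{AS26} applied the principle of~\cite{GFL26} to matrices. They also treated partial sums, with bounds that contain logarithms of $n$ even when the order may be chosen.

For prefixes of arbitrary vectors in the Euclidean unit ball, Banaszczyk~\cite{B12} proved the $\ell_\infty$ bound $O(\sqrt{\log n})$. Kintali's examples have prefix discrepancy $\Omega(\sqrt{\log\log n})$; see~\cite{K26} and the account in~\cite{KL26}. For the Euclidean norm, the optimal bound $O(\sqrt d)$ is proved in~\cite{O26}.

Our starting point is the view of Pesenti and Vladu~\cite{PV23} that a discrepancy bound comes from a trade-off between the error made by a regularizer and the size of its Hessian. We use three recent results as black boxes: the balancing lemma of~\cite{KL26}, the Kannan--Lov\'asz--Simonovits (KLS) inequality~\cite{BKL26}, and a Fisher information estimate from~\cite{AS26}. Only the first is needed for Theorem~\ref{thm:general}.

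\subsection{Organization of the paper}

Section~\ref{sec:overview} explains the argument informally. Section~\ref{sec:framework} constructs the regularized potential and bounds its Hessian. Section~\ref{sec:proof} proves the general maximal theorem. Section~\ref{sec:apps} derives Theorems~\ref{thm:main} and~\ref{thm:matrix} and their consequences, and Section~\ref{sec:discussion} describes what remains open.

\subsection{Notations}

We write $[n]:=\{1,\ldots,n\}$, $\|\cdot\|_F$ for the Frobenius norm, and $\preccurlyeq$ for the positive semidefinite order. The symbols $\lesssim$ and $O(\cdot)$ conceal universal constants. A random vector is \emph{isotropic} if it has mean zero and covariance $I$. Its Poincar\'e constant $C_P(Y)$ is the least $C$ such that $\Var f(Y)\le C\,\E|\nabla f(Y)|^2$ for all locally Lipschitz $f$. If $Y$ has a density $p\in W^{1,1}$, its Fisher information matrix is $J(Y):=\int\nabla p\,\nabla p^\top/p$. The letter $G$ always denotes an independent standard Gaussian vector. Finally, $\mathrm{TV}(x,a)$ is the total variation distance between the laws of a random vector $x$ and its translate $x+a$.

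\section{Technical overview: prefixes of a stationary diffusion}\label{sec:overview}

Let $K$ be the unit ball of the norm. By~\cite{GFL26,KL26}, it is enough to find random \emph{real} coefficients $x_1,\ldots,x_n$ with two properties. All prefixes $\sum_{j\le t}x_jv_j$ should lie in a constant multiple of $K$, and the law of $x$ should change little when a constant is added to any one coordinate.

\paragraph{Confinement from stationarity.}
Suppose that $e^{-\varphi}$ is a density on $K$. Draw a point from it, and let the point diffuse along $v_1$ for time $T$, then along $v_2$, and so on, always preserving the density. Let $x_j$ be the coefficient of its displacement along $v_j$. Every prefix is a difference of two points of $K$, so the first property holds without any union bound.

\paragraph{The cost of changing one coefficient.}
Increasing $x_j$ translates the rest of the trajectory along $v_j$. During a later step $t$, this changes the drift at a rate proportional to $\langle v_t,\nabla^2\varphi\,v_j\rangle$. The information cost is therefore of order
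\[
\frac1T+T\sum_{t}\E\langle v_t,\nabla^2\varphi\,v_j\rangle^2\le\frac1T+TR^2\,\E|\nabla^2\varphi\,v_j|^2.
\]
So we need to bound $\E(\nabla^2\varphi)^2$. A Fisher information bound controls only $\E\nabla^2\varphi$, and the second moment can be infinite. This already happens for the density proportional to $\cos^2$ on an interval.

\paragraph{Regularizing the error.}
Convolving a log-concave density on $K$ with a Gaussian gives a potential $u$ with $0\preccurlyeq\nabla^2u\preccurlyeq I$. Its samples no longer lie in $K$, but the error is explicit: $z-\nabla u(z)\in K$ for every $z$. Moreover, the error map $z\mapsto\nabla u(z)$ contracts every direction on average.

We therefore magnify the error by a factor $q>1$ and feed it into a second, randomly translated copy of $u$. The error of that copy goes into a third one, and so on. The regions of confinement add up to $\sum_\ell q^{-\ell}K$, and the residual error tends to zero. The random translations make the layers independent. As a result, the contributions of the layers to the Hessian also form a convergent geometric series.

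\subsection{Comparison with existing approaches}

Stationary walks were used for online balancing by Liu, Sah and Sawhney~\cite{LSS22} and by Smirnov and Vershynin~\cite{SV26}. The latter walk stays in a convex body by discarding some vectors. We use the walk only to define a measure on coefficients, and then round offline, so that every vector receives a sign.

In~\cite{PV23}, a single regularizer is tuned to balance its error against its curvature. Here the error of each layer is absorbed by the next. The final potential need not be convex, which causes no difficulty because the lemma of~\cite{KL26} applies to arbitrary distributions.

\section{The iterated regularization framework}\label{sec:framework}

\subsection{A rounding criterion}

\begin{lemma}[Lemma~1.4 in~\cite{KL26}]\label{lem:KL}
Let $x$ be a finitely supported random vector in $\R^M$, and let $\chi_1,\ldots,\chi_n\in\R^M$ satisfy $\mathrm{TV}(x,6\chi_j)\le1/3$ for all $j$. Then there are signs such that $\E x+\sum_j\eps_j\chi_j$ belongs to the convex hull of the support of $x$.
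\end{lemma}

We will use it in the following form.

\begin{lemma}\label{lem:criterion}
Let $x$ be a random vector in $\R^M$, let $\mathcal N$ be a seminorm on $\R^M$, and let $\chi_1,\ldots,\chi_n\in\Z^M$. Suppose that $\Pr(\mathcal N(x)\le b)\ge49/50$ and that $\mathrm{TV}(x,6\chi_j)\le1/4$ for all $j$. Then there are signs with $\mathcal N(\sum_j\eps_j\chi_j)\le2b$.
\end{lemma}

\begin{proof}
Fix $\eta>0$. Round each coordinate of $x$ down to a multiple of $1/m$, where the integer $m$ is so large that $\mathcal N$ changes by at most $\eta$. Call the result $x'$. Rounding commutes with integer translations, so $\mathrm{TV}(x',6\chi_j)\le1/4$.

Choose a finite set $F\subseteq\{\mathcal N\le b+\eta\}$ with $\Pr(x'\in F)\ge24/25$, and let $x''$ be $x'$ conditioned on $F$. Then $\mathrm{TV}(x'',6\chi_j)\le1/4+2/25<1/3$. By Lemma~\ref{lem:KL}, some signed sum of the $\chi_j$ is a difference of two points in the convex hull of $F$. Its seminorm is at most $2b+2\eta$. There are finitely many signings, so we can let $\eta\to0$.
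\end{proof}

\subsection{One layer of regularization}

\begin{definition}\label{def:diffuse}
Let $\kappa\in(0,1]$. A random vector $Y\in\R^d$ is \emph{$\kappa$-diffuse} if it has a log-concave density and
\[
\E\,\Cov(Y\mid Y+G)\succcurlyeq\kappa I.
\]
\end{definition}

In words, a noisy observation of $Y$ leaves some uncertainty in every direction. For $Y$ with a log-concave density, let $e^{-u}$ be the density of $\zeta:=Y+G$, and put
\[
m(z):=\E[Y\mid\zeta=z],\qquad C(z):=\Cov(Y\mid\zeta=z),\qquad H(z):=\nabla^2u(z).
\]
For $a\in\R^d$, let $D(z)[a]$ be the derivative of the matrix $H$ at $z$ in direction $a$. The symmetry of third derivatives gives $D(z)[a]\,b=D(z)[b]\,a$.

The next lemma collects standard facts. Its third-derivative estimate is the argument used in stochastic localization~\cite{E13}.

\begin{lemma}\label{lem:layer}
The function $u$ is smooth and bounded below. For all $z,a\in\R^d$,
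\[
\nabla u(z)=z-m(z),\qquad 0\preccurlyeq H(z)=I-C(z)\preccurlyeq I,\qquad\|D(z)[a]\|_F\le2|a|.
\]
Moreover, $\E\nabla u(\zeta)=0$ and $\E\,\nabla u(\zeta)\nabla u(\zeta)^\top=\E H(\zeta)$.
\end{lemma}

\begin{proof}
The density $e^{-u}$ is at most $(2\pi)^{-d/2}$. Up to an additive constant,
\[
u(z)=\tfrac12|z|^2-\log\E\exp\big(\langle z,Y\rangle-\tfrac12|Y|^2\big).
\]
The first three derivatives of the logarithm are the mean, covariance and third central moment of $Y$ given $\zeta=z$. This conditional law is a standard Gaussian times a log-concave function. By the Brascamp--Lieb inequality~\cite{BL76}, its Poincar\'e constant is at most $1$. In particular, $C(z)\preccurlyeq I$.

Write $\bar Y:=Y-m(z)$ and take moments under the conditional law. For any symmetric matrix $B$, the Poincar\'e inequality gives $\Var(\bar Y^\top B\bar Y)\le4\E|B\bar Y|^2\le4\|B\|_F^2$. Hence
\[
|\Tr(D(z)[a]B)|=\big|\Cov\big(\langle a,\bar Y\rangle,\bar Y^\top B\bar Y\big)\big|\le2|a|\,\|B\|_F,
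\]
which proves the bound on $D$.

Finally, $\nabla u(\zeta)=\E[G\mid\zeta]$ and $\Cov(G\mid\zeta)=C(\zeta)$. The last two identities follow from the laws of total expectation and total covariance for $G$.
\end{proof}

There are two convenient ways to check Definition~\ref{def:diffuse}. The first is an instance of Stam's inequality.

\begin{lemma}\label{lem:sufficient}
Let $Y$ have a log-concave density.
\begin{enumerate}
\item[(a)] If $J(Y)\preccurlyeq I$, then $Y$ is $\frac12$-diffuse.
\item[(b)] We have $\E\,\Cov(Y\mid Y+G)\succcurlyeq\Cov(Y)/(C_P(Y)+2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $p$ be the density of $Y$. Differentiating either factor of the convolution shows that $\nabla u(\zeta)=\E[G\mid\zeta]=-\E[\nabla\log p(Y)\mid\zeta]$. Thus $\nabla u(\zeta)$ is a conditional expectation of $\frac12(G-\nabla\log p(Y))$, whose second moment matrix is $\frac14(I+J(Y))\preccurlyeq\frac12I$. By Lemma~\ref{lem:layer}, $I-\E C(\zeta)=\E H(\zeta)\preccurlyeq\frac12I$.

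(b) We have $C_P(\zeta)\le C_P(Y)+1$. Also, $\nabla m=C$ and $C^2\preccurlyeq C$. Therefore, for every $a$,
\begin{align*}
\Var\langle a,Y\rangle&=\E\,a^\top C(\zeta)a+\Var\langle a,m(\zeta)\rangle\\
&\le\E\,a^\top C(\zeta)a+(C_P(Y)+1)\,\E|C(\zeta)a|^2\le(C_P(Y)+2)\,\E\,a^\top C(\zeta)a.\qedhere
\end{align*}
\end{proof}

\subsection{Bounds for the iterated potential}

We now build a potential that confines as well as the original density, up to a constant, and whose Hessian has a bounded second moment. All derivatives below are in $x$, with $Z$ fixed.

\begin{proposition}\label{prop:cascade}
Let $\|\cdot\|$ be a seminorm on $\R^d$, and let $Y$ be $\kappa$-diffuse with $\|Y\|\le1$ almost surely. Put $\nu:=26\kappa^{-3/2}$. For every $p>0$ there are a finite-dimensional random pair $(X,Z)$, smooth functions $\varphi_Z:\R^d\to\R$ and points $c(Z)\in\R^d$ with the following properties.
\begin{enumerate}
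\item[(i)] Given $Z$, the vector $X$ has density proportional to $e^{-\varphi_Z}$.
\item[(ii)] $\Pr\big(\|X-c(Z)\|>10/\kappa\big)\le p$.
\item[(iii)] $\E|\nabla^2\varphi_Z(X)\,a|^2\le\nu^2|a|^2$ for all $a\in\R^d$.
\item[(iv)] The pair $(X,Z)$ has finite moments of all orders, and $\varphi_Z(x)-|x|^2/2$ is bounded below. Both $|\nabla\varphi_Z(x)|$ and $\|\nabla^2\varphi_Z(x)\|_{\op}$ are at most $C_0(1+|x|+|Z|)$, where $C_0$ does not depend on $x$ or $Z$.
\end{enumerate}
\end{proposition}

It is essential that $\nu$ depends on neither $p$ nor $d$. The constant $C_0$ may depend on both, and it is used only to justify limits.

\begin{proof}
Set $q:=e^{\kappa/8}$, and let $L$ be a large integer. For $x\in\R^d$ and $Z=(Z_0,\ldots,Z_{L-1})\in(\R^d)^L$, define
\[
y_0:=x,\qquad\zeta_\ell:=Z_\ell+y_\ell,\qquad y_{\ell+1}:=q\,\nabla u(\zeta_\ell)\qquad(0\le\ell<L),
\]
and
\[
\varphi_Z(x):=\tfrac12|x|^2+\sum_{\ell<L}u(\zeta_\ell).
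\]
For fixed $x$, the vector $y_\ell$ depends only on $Z_0,\ldots,Z_{\ell-1}$. Hence $(x,Z)\mapsto(x,\zeta_0,\ldots,\zeta_{L-1})$ is a triangular diffeomorphism with Jacobian determinant $1$. It follows that $(2\pi)^{-d/2}e^{-\varphi_Z(x)}$ is a probability density in $(x,Z)$. Let $(X,Z)$ have this density. Then (i) holds, and
\begin{equation}\label{eq:indep}
X,\zeta_0,\ldots,\zeta_{L-1}\text{ are independent, with }X\sim G\text{ and }\zeta_\ell\sim Y+G.
\end{equation}

\medskip\noindent\emph{Confinement.}
By Lemma~\ref{lem:layer}, $y_\ell=m(\zeta_\ell)-Z_\ell+q^{-1}y_{\ell+1}$. With $c(Z):=-\sum_{\ell<L}q^{-\ell}Z_\ell$, this telescopes to
\[
X-c(Z)=\sum_{\ell<L}q^{-\ell}m(\zeta_\ell)+q^{-L}y_L.
\]
Since $\|m(z)\|\le1$ for all $z$, the sum has seminorm at most $(1-q^{-1})^{-1}\le9/\kappa$. By~\eqref{eq:indep}, the law of $y_L=q\nabla u(\zeta_{L-1})$ does not depend on $L$. So (ii) holds once $L$ is large enough.

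\medskip\noindent\emph{Derivatives.}
Define $\Psi_L:=0$ and
\[
\Psi_\ell(y):=u(Z_\ell+y)+\Psi_{\ell+1}\big(q\nabla u(Z_\ell+y)\big),
\]
so that $\varphi_Z(x)=|x|^2/2+\Psi_0(x)$. Write $s_\ell:=\nabla\Psi_\ell(y_\ell)$ and $N_\ell:=\nabla^2\Psi_\ell(y_\ell)$. Let $g_\ell,H_\ell,D_\ell$ be the values of $\nabla u,H,D$ at $\zeta_\ell$. The chain rule gives
\begin{align}
s_\ell&=g_\ell+qH_\ell s_{\ell+1},\label{eq:grad}\\
N_\ell&=H_\ell+qD_\ell[s_{\ell+1}]+q^2H_\ell N_{\ell+1}H_\ell,\label{eq:hess}
\end{align}
with $s_L=0$ and $N_L=0$.

The map $\nabla u$ is Lipschitz, so each $g_\ell$ grows at most linearly in $(x,Z)$. Since $H$ and $D$ are bounded, the recursions give the growth bounds in (iv). The rest of (iv) follows from the lower bound on $u$, from~\eqref{eq:indep}, and from $Z_\ell=\zeta_\ell-y_\ell$.

The recursions also show that $(s_{\ell+1},N_{\ell+1})$ is a function of $\zeta_{\ell+1},\ldots,\zeta_{L-1}$ alone. By~\eqref{eq:indep}, it is independent of $(g_\ell,H_\ell,D_\ell)$. We combine this with the contraction estimate
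\begin{equation}\label{eq:contract}
\E H_\ell^2\preccurlyeq\E H_\ell\preccurlyeq(1-\kappa)I,
\end{equation}
which holds because $Y$ is $\kappa$-diffuse.

\medskip\noindent\emph{The gradient.}
Downward induction in~\eqref{eq:grad} gives $\E s_\ell=0$. Let $\Sigma_\ell:=\E s_\ell s_\ell^\top$. The cross terms vanish by independence, so
\[
\Sigma_\ell=\E H_\ell+q^2\,\E[H_\ell\Sigma_{\ell+1}H_\ell].
\]
Now $q^2(1-\kappa)\le e^{-3\kappa/4}\le1-\kappa/2$. By~\eqref{eq:contract}, we get $\|\Sigma_\ell\|_{\op}\le1+(1-\kappa/2)\|\Sigma_{\ell+1}\|_{\op}$. Therefore $\|\Sigma_\ell\|_{\op}\le2/\kappa$ for all $\ell$.

\medskip\noindent\emph{The Hessian.}
Let $\nu_\ell:=\sup_{|a|=1}(\E|N_\ell a|^2)^{1/2}$, and fix a unit vector $a$. We bound the three terms of~\eqref{eq:hess} applied to $a$. First, $|H_\ell a|\le1$. Next, $D_\ell[s_{\ell+1}]a=D_\ell[a]s_{\ell+1}$, so independence and Lemma~\ref{lem:layer} give
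\[
\E|D_\ell[s_{\ell+1}]a|^2=\E\Tr\big(D_\ell[a]\,\Sigma_{\ell+1}D_\ell[a]\big)\le\frac2\kappa\,\E\|D_\ell[a]\|_F^2\le\frac8\kappa.
\]
Finally, conditioning on $\zeta_\ell$ and using~\eqref{eq:contract},
\[
\E|H_\ell N_{\ell+1}H_\ell a|^2\le\E|N_{\ell+1}(H_\ell a)|^2\le\nu_{\ell+1}^2\,\E|H_\ell a|^2\le(1-\kappa)\nu_{\ell+1}^2.
\]
We have $q^2\sqrt{1-\kappa}\le e^{-\kappa/4}\le1-\kappa/5$ and $1+q\sqrt{8/\kappa}\le5/\sqrt\kappa$. The triangle inequality in $L^2$ now yields
\[
\nu_\ell\le\frac5{\sqrt\kappa}+\Big(1-\frac\kappa5\Big)\nu_{\ell+1}.
\]
Thus $\nu_0\le25\kappa^{-3/2}$. Since $\nabla^2\varphi_Z(X)=I+N_0$, this proves (iii).
\end{proof}

\section{The maximal theorem}\label{sec:proof}

We state the result for set systems with a spanning path of low crossing number, a notion familiar from range searching~\cite{CW89}.

\begin{definition}
A \emph{$k$-tour} on $[n]$ is a sequence of subsets $\varnothing=S_0,S_1,\ldots,S_M$ such that consecutive sets differ in exactly one element, and each element is inserted or deleted at most $k$ times in total.
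\end{definition}

The prefixes of one order form a $1$-tour. The prefixes of $k$ orders lie on a $2k$-tour. If $[n]$ is the vertex set of a rooted tree, a depth-first traversal places all root-to-vertex paths on a $2$-tour.

\begin{theorem}\label{thm:general}
Let $\|\cdot\|$ be a seminorm on $\R^d$, and suppose that some $\kappa$-diffuse $Y$ satisfies $\|Y\|\le1$ almost surely. Let $v_1,\ldots,v_n\in\R^d$, with $\delta$ and $R$ as in~\eqref{eq:params}, and let $S_0,\ldots,S_M$ be a $k$-tour with $k\ge1$. Then there is $\eps\in\{\pm1\}^n$ such that
\[
\max_{t\le M}\Big\|\sum_{j\in S_t}\eps_jv_j\Big\|\le3500\,\kappa^{-7/4}\sqrt{k\delta R}.
\]
\end{theorem}

We may assume that some $v_j$ is nonzero. Both sides are homogeneous in the vectors, so we rescale them to have
\begin{equation}\label{eq:scale}
k\nu\delta R=\frac1{288},\qquad\text{where }\nu=26\kappa^{-3/2}.
\end{equation}
Since $40\sqrt{288\cdot26}<3500$, it suffices to prove the bound $40/\kappa$.

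\subsection{The diffusion}

Let $j(t)$ be the element that changes at step $t$. Put $w_t:=v_{j(t)}$ if it is inserted and $w_t:=-v_{j(t)}$ if it is deleted. Then
\begin{equation}\label{eq:bessel}
\sum_{t\le M}w_tw_t^\top\preccurlyeq kR^2I.
\end{equation}
Let $\chi_j\in\{0,1\}^M$ be the indicator of $\{t:j(t)=j\}$, and define a seminorm on $\R^M$ by
\[
\mathcal N(x):=\max_{t\le M}\Big\|\sum_{i\le t}x_iw_i\Big\|.
\]
Each deletion cancels the preceding insertion of the same element. Hence
\begin{equation}\label{eq:target}
\mathcal N\Big(\sum_j\eps_j\chi_j\Big)=\max_{t\le M}\Big\|\sum_{j\in S_t}\eps_jv_j\Big\|.
\end{equation}

Apply Proposition~\ref{prop:cascade} with $p:=1/(50(M+1))$, and call the resulting pair $(X_0,Z)$. Set $T:=2/(\nu\delta R)$, and let $w(r):=w_t$ for $r\in[(t-1)T,tT)$. With $B$ an independent scalar Brownian motion, consider the system
\begin{equation}\label{eq:sde}
\mathrm d\xi_r=-\tfrac12\big\langle w(r),\nabla\varphi_Z(X_r)\big\rangle\dd r+\mathrm dB_r,\qquad X_r=X_0+\int_0^rw(s)\dd\xi_s,\qquad\xi_0=0.
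\end{equation}
By Proposition~\ref{prop:cascade}(iv), the drift is locally Lipschitz and has linear growth. So there is a unique strong solution on $[0,MT]$. Our random coefficients are
\[
x_t:=\xi_{tT}-\xi_{(t-1)T}\qquad(1\le t\le M).
\]

\begin{lemma}\label{lem:stationary}
For every $r$, the pair $(X_r,Z)$ has the same law as $(X_0,Z)$. Consequently, $\Pr(\mathcal N(x)\le20/\kappa)\ge49/50$.
\end{lemma}

\begin{proof}
Condition on $Z$ and consider step $t$. If $w_t=0$, the point $X_r$ does not move. Otherwise it stays on a line $\{y+sw_t:s\in\R\}$ with $y\perp w_t$. Its coordinate on this line solves $\mathrm ds=-\frac12f'(s)\dd r+\mathrm dB_r$, where $f(s):=\varphi_Z(y+sw_t)$. This Langevin diffusion preserves the probability density proportional to $e^{-f}$, which is the conditional density of $e^{-\varphi_Z}$ on the line. The first claim follows by induction on $t$.

By Proposition~\ref{prop:cascade}(ii) and our choice of $p$, with probability at least $49/50$ we have $\|X_{tT}-c(Z)\|\le10/\kappa$ for all $0\le t\le M$. It remains to note that $\sum_{i\le t}x_iw_i=X_{tT}-X_0$.
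\end{proof}

\subsection{Sensitivity to one sign}

\begin{lemma}\label{lem:shift}
For every $j\in[n]$ and $\lambda>0$, we have $\mathrm{TV}(x,\lambda\chi_j)\le\lambda\sqrt{k\nu\delta R/2}$.
\end{lemma}

\begin{proof}
Let $h(r):=1/T$ during the steps $t$ with $j(t)=j$, and $h(r):=0$ otherwise. Then $\int h^2\le k/T$. Insertions and deletions of $j$ alternate, so
\[
\int_0^rw(s)h(s)\dd s=a(r)\,v_j\qquad\text{for a deterministic function }a(r)\in[0,1].
\]
For $\eta\in(0,1)$, define
\[
\xi'_r:=\xi_r+\eta\int_0^rh(s)\dd s,\qquad X'_r:=X_0+\int_0^rw(s)\dd\xi'_s=X_r+\eta\,a(r)v_j.
\]
The vector of increments of $\xi'$ is $x+\eta\chi_j$. Moreover, $\xi'$ satisfies~\eqref{eq:sde} with an additional drift:
\[
\mathrm d\xi'_r=\Big(-\tfrac12\big\langle w(r),\nabla\varphi_Z(X'_r)\big\rangle+\beta_r\Big)\dd r+\mathrm dB_r,
\]
where
\[
\beta_r:=\eta h(r)+\tfrac12\big\langle w(r),\nabla\varphi_Z(X_r+\eta a(r)v_j)-\nabla\varphi_Z(X_r)\big\rangle.
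\]
Since $X_r=X'_r-\eta a(r)v_j$, the total drift is again a locally Lipschitz function of $X'_r$ with linear growth. Girsanov's theorem therefore applies to both processes, conditionally on $(X_0,Z)$; see~\cite[Section~3.5]{KS91}. It shows that the relative entropy of the law of $(X_0,Z,\xi')$ with respect to that of $(X_0,Z,\xi)$ is $\frac12\E\int_0^{MT}\beta_r^2\dd r$. By Pinsker's inequality and data processing,
\begin{equation}\label{eq:pinsker}
\mathrm{TV}(x,\eta\chi_j)^2\le\frac14\,\E\int_0^{MT}\beta_r^2\dd r.
\end{equation}

As $\eta\to0$,
\[
\frac{\beta_r}{\eta}\longrightarrow h(r)+\tfrac12a(r)\big\langle w(r),\nabla^2\varphi_Z(X_r)v_j\big\rangle.
\]
By Proposition~\ref{prop:cascade}(iv), these quotients are dominated by a fixed multiple of $1+|X_r|+|Z|$. This function is square-integrable over time and probability, by Lemma~\ref{lem:stationary}. Write $N:=\nabla^2\varphi_Z(X_0)$. Dominated convergence and stationarity give
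\begin{align*}
\lim_{\eta\to0}\frac1{\eta^2}\,\E\int_0^{MT}\beta_r^2\dd r
&\le\frac{2k}T+\frac T2\sum_{t\le M}\E\langle w_t,Nv_j\rangle^2\\
&\le\frac{2k}T+\frac T2\,kR^2\,\E|Nv_j|^2&&\text{(by~\eqref{eq:bessel})}\\
&\le\frac{2k}T+\frac T2\,kR^2\nu^2\delta^2&&\text{(by Proposition~\ref{prop:cascade}(iii))}\\
&=2k\nu\delta R&&\text{(by the choice of $T$).}
\end{align*}
With~\eqref{eq:pinsker}, this shows that $\limsup_{\eta\to0}\mathrm{TV}(x,\eta\chi_j)/\eta\le\sqrt{k\nu\delta R/2}$. Finally, the triangle inequality and translation invariance give $\mathrm{TV}(x,\lambda\chi_j)\le m\,\mathrm{TV}(x,\lambda\chi_j/m)$ for every positive integer $m$. Let $m\to\infty$.
\end{proof}

\subsection{Putting the two estimates together}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Lemma~\ref{lem:shift} and~\eqref{eq:scale}, $\mathrm{TV}(x,6\chi_j)\le6/\sqrt{576}=1/4$ for every $j$. By Lemma~\ref{lem:stationary}, we can apply Lemma~\ref{lem:criterion} with $b=20/\kappa$. We obtain signs for which~\eqref{eq:target} is at most $40/\kappa$, as required.
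\end{proof}

\section{Applications}\label{sec:apps}

We state the applications for prefixes. The proofs of Theorems~\ref{thm:main} and~\ref{thm:matrix} work unchanged for any $k$-tour, with an additional factor $\sqrt k$.

\subsection{Arbitrary norms}

We use the KLS inequality in the following form. It follows from the isotropic case by a linear change of variables.

\begin{theorem}[Theorem~1.1 in~\cite{BKL26}]\label{thm:KLS}
Every random vector $Y$ with a log-concave density satisfies $C_P(Y)\lesssim\|\Cov(Y)\|_{\op}$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda$ be a large universal constant, and let $Y$ be $X$ conditioned on the event $\mathcal E:=\{\|X\|\le\lambda\E\|X\|\}$. This event is convex, so $Y$ is log-concave. Markov's inequality gives $\Pr(\mathcal E^c)\le1/\lambda$.

For a unit vector $a$, the variable $\langle a,X\rangle$ is log-concave with mean $0$ and variance $1$, so its fourth moment is $O(1)$. By Cauchy--Schwarz, the event $\mathcal E^c$ contributes $O(\lambda^{-1/2})$ to its first two moments. Thus $\frac12I\preccurlyeq\Cov(Y)\preccurlyeq2I$ when $\lambda$ is large enough.

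By Theorem~\ref{thm:KLS} and Lemma~\ref{lem:sufficient}(b), $Y$ is $\kappa$-diffuse for a universal $\kappa>0$. Apply Theorem~\ref{thm:general} to the norm $\|\cdot\|/(\lambda\E\|X\|)$.
\end{proof}

\begin{corollary}[Strong Koml\'os bound for bounded operators]\label{cor:strong}
Let $K$ be a symmetric convex body whose uniform distribution is isotropic, such as $[-\sqrt3,\sqrt3]^d$. If $|v_j|\le1$ for all $j$, then there are signs for which all prefix sums lie in $O(\sqrt R)\cdot K$.
\end{corollary}

\begin{proof}
Take $X$ uniform on $K$ and the norm with unit ball $K$, so that $\E\|X\|\le1$.
\end{proof}

For the cube, Theorem~\ref{thm:KLS} is not needed, since the Poincar\'e inequality tensorizes.

\subsection{Matrix discrepancy}

The following statement is the case $t=1$ of~\cite[Lemma~3.3]{AS26}. The density there is a Gaussian multiplied by $\exp(-\mathcal U(\sum_jx_jA_j))$, where $\mathcal U$ is a convex spectral barrier. In particular, it is log-concave.

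\begin{lemma}[\cite{AS26}]\label{lem:AS}
There are universal constants $c_1,C_1>0$ with the following property. Let $A_1,\ldots,A_n$ be real symmetric matrices with $\|\sum_jA_j^2\|_{\op}\le c_1$ and Gram matrix $\Gamma=(\Tr A_iA_j)_{i,j}$. Then there is a random vector $W\in\R^n$ with a log-concave density in $W^{1,1}$ such that $\|\sum_jW_jA_j\|_{\op}<1$ almost surely and $J(W)\preccurlyeq I+C_1\Gamma$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
View each Hermitian matrix as a real symmetric matrix of twice the size. This preserves operator norms and doubles $\Gamma$, so we may assume that the matrices are real. We may also assume that they are not all zero.

Put $\rho^2:=\sigma^2/c_1+C_1\|\Gamma\|_{\op}$ and apply Lemma~\ref{lem:AS} to the matrices $A_j/\rho$. The resulting vector has $J(W)\preccurlyeq2I$. Hence $Y:=\sqrt2\,W$ is $\frac12$-diffuse by Lemma~\ref{lem:sufficient}(a). It satisfies $\|Y\|\le1$ for the seminorm
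\[
\|x\|:=\frac1{\sqrt2\rho}\Big\|\sum_jx_jA_j\Big\|_{\op}\qquad(x\in\R^n).
\]
Apply Theorem~\ref{thm:general} to the standard basis of $\R^n$, for which $\delta=R=1$.
\end{proof}

\begin{corollary}\label{cor:KS}
\begin{enumerate}
\item[(a)] Let $A_1,\ldots,A_n\succcurlyeq0$ satisfy $\sum_jA_j\preccurlyeq I$ and $\Tr A_j\le\alpha$. There are signs such that $\|\sum_{j\in S}\eps_jA_j\|_{\op}\lesssim\sqrt\alpha$ for every interval $S\subseteq[n]$.
\item[(b)] List the edges of a simple graph of maximum degree $\Delta$ in any order. There is a signing for which every interval of edges has a signed adjacency matrix of norm $O(\sqrt\Delta)$.
\end{enumerate}
\end{corollary}

\begin{proof}
An interval is a difference of two prefixes. In (a), $A_j^2\preccurlyeq\alpha A_j$ gives $\sigma^2\le\alpha$. The matrix $\Gamma$ has nonnegative entries and row sums $\Tr(A_i\sum_jA_j)\le\alpha$, so $\|\Gamma\|_{\op}\le\alpha$. In (b), represent the edge $\{a,b\}$ by $e_ae_b^\top+e_be_a^\top$. Then $\sigma^2=\Delta$ and $\Gamma=2I$.
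\end{proof}

\subsection{Rearrangements}

Chobanyan's transference argument~\cite{C94} turns bounds on signed prefixes into bounds for the Steinitz problem.

\begin{corollary}\label{cor:steinitz}
In the setting of Theorem~\ref{thm:main}, there is a permutation $\pi$ of $[n]$ such that
\[
\max_{t\le n}\Big\|\sum_{j\le t}v_{\pi(j)}-\frac tn\sum_{j\le n}v_j\Big\|\lesssim\sqrt{\delta R}\;\E\|X\|.
\]
The analogous statement holds for matrices, with the bound of Theorem~\ref{thm:matrix}.
\end{corollary}

\begin{proof}
Subtract the average from each vector. This at most doubles $\delta$ and does not increase $R$, so we may assume that $\sum_jv_j=0$. Order the vectors so as to minimize the largest norm $b$ of a partial sum. For this order, choose signs by Theorem~\ref{thm:main}, and let $b'$ be their prefix discrepancy.

Now list the vectors with sign $+1$ in their current order, followed by those with sign $-1$ in reverse order. Since the total is zero, each new partial sum has the form
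\[
\pm\frac12\Big(\sum_{j\le t}v_j\pm\sum_{j\le t}\eps_jv_j\Big).
\]
By minimality, $b\le(b+b')/2$, and so $b\le b'$. For matrices, run the same argument on the standard basis of $\R^n$, using Theorem~\ref{thm:general} with the seminorm from the proof of Theorem~\ref{thm:matrix}.
\end{proof}

\section{Discussion on unbounded operators}\label{sec:discussion}

Our bounds are free of the dimension and of the length, but they depend on $R/\delta$. For a prescribed order some such dependence is necessary~\cite{K26}, and we do not claim that the square root is optimal. It arises because changing one coefficient translates the entire future of the diffusion, and every later step pays for that translation.

For this reason, we do not settle two problems about arbitrary sequences. One is Spencer's question of whether all sequences in $[-1,1]^d$ have $\ell_\infty$ prefix discrepancy $O(\sqrt d)$. The other is whether every zero-sum family in the Euclidean unit ball can be ordered with partial sums $O(1)$ in $\ell_\infty$. Corollary~\ref{cor:steinitz} answers the second when $R=O(1)$. Our proof is also not an efficient algorithm, because the final rounding relies on Lemma~\ref{lem:KL}.

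\end{document}
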